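\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\G{\mathbf{G}}
\newcommand\F{\mathbb{F}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\SL{\operatorname{SL}}

\begin{document}

\title[Strongly dense free subgroups from three flags]{Strongly dense free subgroups from three flags and a maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Breuillard, Green, Guralnick and Tao proved that a semisimple algebraic group over an uncountable algebraically closed field contains a free subgroup of rank two whose nonabelian subgroups are all Zariski dense. We give a short proof which treats all types and characteristics at once. The generators are explicit, and density follows from a maximum principle on a finite graph. No induction on the group, classification of subgroups or theorem on word maps is used. The method also yields such subgroups in split semisimple groups over every field that is not algebraic over a finite field.
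\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}\label{sec:intro}

A semisimple algebraic group\footnote{All semisimple groups below are connected and nontrivial, and topological terms refer to the Zariski topology.} over a large field has many free subgroups, and one can ask how thoroughly such a subgroup can fill out the ambient group. Tits \cite{tits} showed that in characteristic zero every dense subgroup contains a dense free subgroup. Borel \cite{borel-dom} showed that nontrivial word maps are dominant, which gives free subgroups in which every nontrivial element generates a dense subgroup of a maximal torus.

Breuillard, Green, Guralnick and Tao \cite{bggt} introduced a more demanding condition. A subgroup of $\G$ is \emph{strongly dense} if any two of its elements that do not commute generate a dense subgroup of $\G$. They proved that strongly dense free subgroups exist over every uncountable algebraically closed field, leaving aside type $C_2$ in characteristic $3$. They settled that case by a separate argument in \cite[Appendix D]{bggt-exp}, a paper which applies the theorem to expansion in finite groups of Lie type. Our purpose is to give a short proof of the whole result, in the following form.

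\begin{theorem}[Existence of strongly dense free subgroups]\label{main}
Let $L$ be an algebraically closed field that is not algebraic over its prime field, for instance an uncountable one. For every semisimple algebraic group $\G$ over $L$, the group $\G(L)$ contains a strongly dense free subgroup of rank two.
\end{theorem}

We know of two earlier proofs for uncountable $L$. The one in \cite{bggt} uses Borel's theorem to reduce to ruling out semisimple subgroups of maximal rank. These are then eliminated by induction on $\dim \G$, using their classification and their composition factors on small modules. Breuillard, Guralnick and Larsen \cite{bgl} later dispensed with Borel's theorem. They start from division algebras of prime degree, prove a specialization theorem by means of Bruhat--Tits theory, and choose suitable subgroups type by type. Their argument applies to split groups over fields of transcendence degree at least $1$ in characteristic zero, and at least $2$ in positive characteristic.

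Here is the idea of the present proof, which occupies Sections \ref{sec:dense} and \ref{sec:flags} and uses only the basic structure theory of semisimple groups. We regard the free group as the fundamental group of the graph with two vertices joined by three edges. To each edge we attach a flag and an element of $\G(k(t))$, where $k$ is a field of constants. If a nonabelian subgroup had nondense image, its commutator subgroup would fix a nonzero vector in a module without $\G$-invariants. Transporting this vector around the corresponding covering graph and taking its degree in $t$ gives a function on the vertices. Since the flags are pairwise opposite, this function obeys a maximum principle, and so is constant on a finite subgraph that has a vertex of valence three. At that vertex all three flags constrain the leading coefficient of the vector, and they force it to vanish.

Several ingredients are borrowed. Working with contracting elements over a valued field goes back to Tits \cite{tits}, and testing density by the specialization of invariant subspaces is central to \cite{bggt,bgl}. Lemma \ref{fixed} is a variant of Chevalley's theorem on stabilizers of lines \cite[5.1]{borel-book}. We use graphs in the manner of Stallings \cite{stallings}. Building representations from triples of flags on a trivalent graph is familiar from Fock and Goncharov \cite{fg}, and factoring unipotent elements along a reduced word is familiar from Lusztig \cite{lusztig}. The fixed vector argument at the end of Section \ref{sec:flags} is akin to those in the theory of epimorphic subgroups \cite{bb,tt}. No result of these works is assumed.

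Since the construction is explicit, it adapts to small fields.

\begin{theorem}[Split groups over small fields]\label{small}
Let $\G$ be a split semisimple group over a field $E$ that is not algebraic over a finite field. Then $\G(E)$ contains a strongly dense free subgroup of rank two.
\end{theorem}

The hypothesis on $E$ is necessary, as otherwise $\G(E)$ is locally finite. The cases $E=\Q$, $\overline{\Q}$ and $\F_p(t)$ are not covered by the theorems of \cite{bgl} quoted above. Theorem \ref{small} confirms, for split groups, a suggestion made at the end of \cite[Section 4]{bggt}. It is proved in Section \ref{sec:fields}, where we also recover the fact that generic pairs generate strongly dense free subgroups. We do not address \cite[Problem 1]{bggt}, which asks for a strongly dense free subgroup inside a prescribed dense subgroup.

\section{Strongly dense free subgroups of $\G(k(t))$}\label{sec:dense}

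Let $k \subset L$ be the algebraic closure of the prime field, choose $t \in L \setminus k$, and put $K=k(t)$. Every semisimple group over $L$ comes from one over $k$ by extension of scalars \cite[Chapters 9, 10]{springer}, so we take $\G$ to be defined over $k$. We shall construct our subgroup inside $\G(K)$. A subgroup of $\G(K)$ is dense in $\G(L)$ exactly when no nonzero element of $K[\G]$ vanishes on it, as one sees by expanding functions in a basis of $L$ over $K$.

A \emph{module} will be a finite-dimensional rational representation $V$ of $\G$ over $k$. We write $V^{\G}$ for its invariants and $V_K$ for $V \otimes_k K$. A cocharacter $\lambda$ of $\G$ gives a grading $V=\bigoplus_{m \in \Z} V_m$, where $\lambda(s)$ acts on $V_m$ as $s^m$. The notation $V_{\leq 0}$, $V_{<0}$, and so on, refers to the corresponding sums of the $V_m$.

The proof has three steps.\vspace{6pt}

\emph{Step 1:} reduction to a statement about fixed vectors.\vspace{3pt}

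\emph{Step 2:} construction of the generators, and an estimate for their effect on degrees.\vspace{3pt}

\emph{Step 3:} exclusion of fixed vectors by the maximum principle.\vspace{6pt}

The data for the construction come from the next proposition, which involves neither $t$ nor the free group. Its proof is given in Section \ref{sec:flags}.

\begin{proposition}[Three flags]\label{flags}
There exist a cocharacter $\lambda$ of $\G$ and elements $n,g_1,g_2,g_3 \in \G(k)$, with $n\lambda(s)n^{-1}=\lambda(s)^{-1}$ for all $s$, such that every module $V$ satisfies
\begin{enumerate}
\item[(i)] $g_iV_{\leq 0} \cap g_jV_{<0}=0$ whenever $i \neq j$;
\item[(ii)] $g_1V_{\leq 0} \cap g_2V_{\leq 0} \cap g_3V_{\leq 0} \subseteq V^{\G}$.
\end{enumerate}
\end{proposition}

We begin with \emph{Step 1}.

\begin{lemma}\label{fixed}
If a subgroup $\Gamma \leq \G(K)$ is not dense, then there is a module $V$ with $V^{\G}=0$ such that $[\Gamma,\Gamma]$ fixes a nonzero vector of $V_K$.
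\end{lemma}

\begin{proof}
Under right translation, $k[\G]$ is an increasing union of modules. Choose one of them, $M$, for which the space $I=\{f \in M_K : f|_\Gamma=0\}$ is nonzero. This space is stable under $\Gamma$. It is not stable under $\G(k)$, for otherwise every $f \in I$ would satisfy $f(g)=(g\cdot f)(1)=0$ for all $g \in \G(k)$, and hence be zero.

Let $d=\dim I$ and $W=\bigwedge^d M$. The line $\bigwedge^d I \subseteq W_K$ is stable under $\Gamma$ but not under $\G(k)$, so it does not lie in $(W^{\G})_K$. Put $V=W/W^{\G}$. The image of our line in $V_K$ is a $\Gamma$-stable line, and $[\Gamma,\Gamma]$ fixes it pointwise.

Finally, if $w \in W$ is invariant modulo $W^{\G}$, then $g \mapsto gw-w$ is a homomorphism from $\G(k)$ to $W^{\G}$. It is trivial because $\G(k)$ is perfect. Thus $V^{\G}=0$.
\end{proof}

For \emph{Step 2}, take the data of Proposition \ref{flags} and define
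\[ x_i=g_i\,n\,\lambda(t)\,g_i^{-1} \in \G(K), \qquad i=1,2,3. \]
Our generators will be $x_1x_2^{-1}$ and $x_1x_3^{-1}$. Because $n$ inverts $\lambda$, the elements $x_i$ and $x_i^{-1}$ have the same shape:
\begin{equation}\label{shape}
x_i^{\pm 1}=g_i\,n^{\pm 1}\,\lambda(t)\,g_i^{-1}.
\end{equation}

Let $V$ be a module. A nonzero $v \in V_K$ has an expansion in decreasing powers of $t$,
\[ v=t^d\,\overline{v}+(\text{lower order terms}), \qquad 0 \neq \overline{v} \in V. \]
We call $d=\deg v$ its \emph{degree} and $\overline{v}$ its \emph{leading coefficient}. An element $g \in \G(k)$ preserves degrees, and $\overline{gv}=g\overline{v}$.

\begin{lemma}\label{degree}
Let $v \in V_K$ be nonzero and let $v'$ be $x_iv$ or $x_i^{-1}v$. If $\deg v' \leq \deg v$, then $\overline{v} \in g_iV_{\leq 0}$. If $\deg v'<\deg v$, then $\overline{v} \in g_iV_{<0}$.
\end{lemma}

\begin{proof}
By \eqref{shape}, $v'$ has the same degree as $\lambda(t)g_i^{-1}v$. If $g_i^{-1}\overline{v}$ has a nonzero component in $V_m$, then the corresponding component of $\lambda(t)g_i^{-1}v$ has degree $m+\deg v$. Hence $m \leq \deg v'-\deg v$.
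\end{proof}

We come to \emph{Step 3}. Let $\Theta$ be the graph with two vertices $o,o'$ and three edges from $o$ to $o'$, coloured $1,2,3$. Label the edge of colour $i$ by $x_i$ and its reverse by $x_i^{-1}$. For an edge path $\gamma$, let $\rho(\gamma)$ be the product of its labels, read from left to right. The group $F=\pi_1(\Theta,o)$ is free of rank two, and we obtain a homomorphism
\[ \rho : F \to \G(K), \qquad \rho(F)=\langle x_1x_2^{-1},\,x_1x_3^{-1}\rangle. \]

\begin{proposition}[Maximum principle]\label{maximum}
Let $\Delta \leq F$ be nonabelian, and let $V$ be a module with $V^{\G}=0$. Then $\rho(\Delta)$ fixes no nonzero vector of $V_K$.
\end{proposition}

\begin{proof}
Suppose that $\rho(\Delta)$ fixes $v \neq 0$. Let $Y \to \Theta$ be the connected covering with fundamental group $\Delta$, and lift the colours and labels to $Y$. Each vertex of $Y$ meets exactly one edge of each colour. For a vertex $z$, put $v_z=\rho(\gamma)^{-1}v$, where $\gamma$ is a path from the base point of $Y$ to $z$. This does not depend on $\gamma$, since $\rho(\Delta)$ fixes $v$. If $z$ and $z'$ are joined by an edge of colour $i$, then $v_{z'}=x_i^{\pm 1}v_z$.

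As $\Delta$ is nonabelian, $Y$ has a finite connected subgraph with nonabelian fundamental group. Let $X$ be a minimal one. Every vertex of $X$ has valence at least two in $X$, and some vertex has valence three, since $X$ is not a cycle.

Call a vertex $z$ of $X$ \emph{maximal} if $\deg v_z$ is largest among the vertices of $X$. At a maximal vertex, Lemma \ref{degree} gives
\begin{equation}\label{atmax}
\overline{v_z} \in g_iV_{\leq 0} \quad \text{for each colour $i$ of an edge of $X$ at $z$.}
\end{equation}
Suppose that the edge of $X$ of colour $j$ at $z$ led to a vertex that is not maximal. Then Lemma \ref{degree} would give $\overline{v_z} \in g_jV_{<0}$. But $X$ has an edge of another colour $i$ at $z$, so \eqref{atmax} and Proposition \ref{flags}(i) would force $\overline{v_z}=0$, which is impossible.

Thus the neighbours in $X$ of a maximal vertex are maximal, and so all vertices of $X$ are maximal. At a vertex $z$ of valence three, \eqref{atmax} and Proposition \ref{flags}(ii) now give $\overline{v_z} \in V^{\G}=0$, a contradiction.
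\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Recall that a nontrivial normal subgroup of a nonabelian free group is nonabelian. So if $\Delta \leq F$ is nonabelian, then so is $[\Delta,\Delta]$. Proposition \ref{maximum}, applied to $[\Delta,\Delta]$, and Lemma \ref{fixed} show that $\rho(\Delta)$ is dense. In particular $\ker\rho$ is abelian, and being normal it is trivial. Hence $\rho(F)$ is free of rank two and strongly dense.
\end{proof}

\section{Three flags in general position}\label{sec:flags}

It remains to prove Proposition \ref{flags}. We shall take $(g_1,g_2,g_3)=(1,n,u)$, where $n$ represents the longest element of the Weyl group and $u$ is a suitable unipotent element. In this section we identify groups with their $k$-points. The structure theory that we use can be found in \cite[Chapter 8]{springer}.

Fix opposite Borel subgroups $B=TU$ and $B^-=TU^-$. Let $\Pi$ be the set of simple roots and $w_0$ the longest element of the Weyl group. The map $\alpha \mapsto \alpha^*=-w_0\alpha$ is an involution of $\Pi$. For $\alpha \in \Pi$, fix a homomorphism $\SL_2 \to \G$ attached to $\alpha$, and denote the images of
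\[ \begin{pmatrix}1&c\\0&1\end{pmatrix},\quad \begin{pmatrix}1&0\\c&1\end{pmatrix},\quad \begin{pmatrix}c&0\\0&c^{-1}\end{pmatrix},\quad \begin{pmatrix}0&1\\-1&0\end{pmatrix} \]
by $u_\alpha(c)$, $u_{-\alpha}(c)$, $\alpha^\vee(c)$ and $n_\alpha$. The root subgroups are written $U_{\pm\alpha}$. Fix a reduced expression $w_0=s_{\alpha_1}\cdots s_{\alpha_N}$. The roots $\beta_j=s_{\alpha_1}\cdots s_{\alpha_{j-1}}\alpha_j$ are then exactly the positive roots, and each simple root occurs among the $\alpha_j$.

Let $\pi : U \to k^\Pi$ be the homomorphism that records the coordinates along the simple roots. Its kernel is $[U,U]$, because the $U_\alpha$ with $\alpha \in \Pi$ generate $U$.\footnote{To see this standard fact, note that $U_\alpha B^-$ is dense in the parabolic subgroup $P_\alpha=B^- \cup B^-n_\alpha B^-$. So $U_{\alpha_1}\cdots U_{\alpha_N}B^-$ is dense in $P_{\alpha_1}\cdots P_{\alpha_N}=\G$, and the closed subgroup generated by the $U_\alpha$ has dimension $N=\dim U$.}

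First we choose $u$ and $n$.

\begin{lemma}\label{choice}
There are a representative $n$ of $w_0$ and an element $u \in U \cap U^-nU^-$ such that
\begin{enumerate}
\item[(a)] all coordinates of $\pi(u)$ are nonzero;
\item[(b)] $\alpha(n^2) \neq \alpha^*(n^2)$ for every $\alpha \in \Pi$ with $\alpha \neq \alpha^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $c=(c_1,\ldots,c_N) \in (k^\times)^N$, put
\begin{equation}\label{un}
u=u_{\alpha_1}(c_1)\cdots u_{\alpha_N}(c_N), \qquad
n=\alpha_1^\vee(c_1)n_{\alpha_1}\cdots \alpha_N^\vee(c_N)n_{\alpha_N}.
\end{equation}
A multiplication in $\SL_2$ shows that
\[ u_{\alpha_j}(c_j)=u_{-\alpha_j}(c_j^{-1})\,\alpha_j^\vee(c_j)n_{\alpha_j}\,u_{-\alpha_j}(c_j^{-1}). \]
Moreover, if $y$ represents $w$, if $y'$ represents $s_\alpha$ with $\alpha \in \Pi$, and if $w\alpha>0$, then $yU^-y' \subseteq U^-yy'U^-$. Indeed, $y$ conjugates $U_{-\alpha}$ into $U^-$, while $y'$ normalizes the product of the other negative root subgroups. Applying this along the reduced expression gives $u \in U^-nU^-$ for every $c$.

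The $\alpha$-coordinate of $\pi(u)$ is the sum of those $c_j$ for which $\alpha_j=\alpha$. So (a) holds on a nonempty open set of $c$.

For (b), write $n=hn_0$, where $n_0=n_{\alpha_1}\cdots n_{\alpha_N}$ and $h=\prod_j\beta_j^\vee(c_j)$. As $\G$ is semisimple, $h$ ranges over all of $T$. If $\alpha \neq \alpha^*$, the character $\chi=\alpha-\alpha^*$ is nontrivial and fixed by $w_0$. Therefore
\[ \chi(n^2)=\chi(h\cdot n_0hn_0^{-1}\cdot n_0^2)=\chi(h)^2\chi(n_0^2) \]
is a nonconstant function of $c$. So (b) also holds on a nonempty open set, and the two open sets meet.
\end{proof}

Next we choose $\lambda$. Assign distinct primes, all different from the characteristic, to the orbits of $*$ on $\Pi$, and write $p_\alpha$ for the prime assigned to the orbit of $\alpha$. Since $\Pi$ is a basis of the rational character group of $T$, there are an integer $e \geq 1$ and a cocharacter $\lambda$ of $T$ with
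\[ \langle\alpha,\lambda\rangle=e\,p_\alpha \qquad (\alpha \in \Pi). \]
From $p_\alpha=p_{\alpha^*}$ we get $w_0\lambda=-\lambda$, so $n$ inverts $\lambda$.

\begin{lemma}\label{generate}
The subgroup $H$ generated by $\lambda(k^\times)$, $n$ and $u$ is all of $\G$.
\end{lemma}

\begin{proof}
We claim that for distinct $\alpha,\beta \in \Pi$ there is $z \in H \cap T$ with $\beta(z)=1$ and $\alpha(z) \neq 1$. If $\beta \neq \alpha^*$, take $z=\lambda(s)$, where $s^e$ has order $p_\beta$. If $\beta=\alpha^*$, take $z=n^2\lambda(s)$, with $s$ chosen so that $\beta(z)=1$. Then $\alpha(z)=\alpha(n^2)/\beta(n^2) \neq 1$ by (b).

Now consider the additive group $A=\pi(H \cap U) \subseteq k^\Pi$. Taking the commutator with an element $z \in H \cap T$ maps $A$ into itself, and multiplies the coordinate of each simple root $\beta$ by $\beta(z)-1$. Fix $\alpha \in \Pi$. Starting from $\pi(u)$, we can use the claim to kill the other coordinates one at a time. By (a), we are left with a nonzero element of $A$ on the $\alpha$-axis. Conjugation by $\lambda(k^\times)$ then shows that $A$ contains the whole axis.

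Thus $A=k^\Pi$, that is, $(H \cap U)[U,U]=U$. As $U$ is nilpotent, this implies $U \subseteq H$. Hence $H$ also contains $nUn^{-1}=U^-$, and $U$ and $U^-$ generate $\G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flags}]
Let $(g_1,g_2,g_3)=(1,n,u)$, and let $V$ be a module. We have $nV_m=V_{-m}$. Since $\lambda$ is positive on the positive roots, every $v \in V_m$ satisfies
\begin{equation}\label{triangular}
Uv \subseteq v+V_{>m}, \qquad U^-v \subseteq v+V_{<m}.
\end{equation}

(i) The elements $n$, $u$ and $n^{-1}u=(n^{-1}un)n^{-1}$ all lie in $U^-n^{\pm 1}U^-$. So for $i \neq j$ we may write $g_i^{-1}g_j=y\,n^{\pm 1}y'$ with $y,y' \in U^-$. As $U^-$ preserves $V_{\leq 0}$ and $V_{<0}$,
\[ V_{\leq 0} \cap g_i^{-1}g_jV_{<0}=y\,(V_{\leq 0} \cap V_{>0})=0. \]

(ii) Let $v \in V_{\leq 0} \cap nV_{\leq 0} \cap uV_{\leq 0}$. The first two conditions say that $v \in V_0$, so $\lambda(k^\times)$ fixes $v$. The vector $u^{-1}v$ lies both in $V_{\leq 0}$ and in $v+V_{>0}$, so $u$ fixes $v$. Write $u=yny'$ with $y,y' \in U^-$, so that $y^{-1}v=ny'v$. By \eqref{triangular}, the left side lies in $v+V_{<0}$ and the right side in $nv+V_{>0}$. Comparing components in $V_0$ gives $nv=v$. By Lemma \ref{generate}, $v \in V^{\G}$.
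\end{proof}

The proof of Theorem \ref{main} is now complete.

\section{Generic pairs and small fields}\label{sec:fields}

Theorem \ref{main} does not depend on this section. We first deduce the generic form of the theorem, which is the form used for the applications in \cite{bggt}.

\begin{corollary}[Generic pairs]\label{generic}
Let $\G$ and $L$ be as in Theorem \ref{main}. Outside a countable union of proper closed subvarieties of $\G(L) \times \G(L)$, every pair freely generates a strongly dense subgroup.
\end{corollary}

\begin{proof}
Lemma \ref{fixed} holds, with the same proof, for subgroups of $\G(L)$. It needs only countably many modules $V$, since $M$ can be taken from a fixed sequence exhausting $k[\G]$. For such a $V$ and noncommuting $w_1,w_2 \in F$, consider the pairs $(a,b)$ for which $w_1(a,b)$ and $w_2(a,b)$ have a common nonzero fixed vector in $V_L$. This is a rank condition, so it defines a closed set, which is proper by Proposition \ref{maximum}. A pair outside all these sets defines a homomorphism $F \to \G(L)$ to which the last paragraph of Section \ref{sec:dense} applies.
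\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
A split semisimple group comes from a split group over the prime field, and $E$ contains either $\Q$ or a rational function field $\F_p(s)$. So it suffices to treat these two fields. Let $k$ be the algebraic closure of the prime field. We take $T$ split, and the homomorphisms $\SL_2 \to \G$ defined over the prime field.\vspace{6pt}

\emph{Case 1. $E=\F_p(s)$.} Let $c \in (k^\times)^N$ be as in the proof of Lemma \ref{choice}. Choose $\theta \in k$ and polynomials $\tilde c_j \in \F_p[s]$ with $\tilde c_j(\theta)=c_j$, and let $f \in \F_p[s]$ be the minimal polynomial of $\theta$. Put $t=1/(s-\theta)$, and let $O \subset K=k(t)$ be the local ring at $s=\theta$. Elements of $\G(O)$ preserve degrees, and act on leading coefficients through their values at $\theta$.

Using $\tilde c$ in \eqref{un} gives elements $\tilde n,\tilde g_i \in \G(O) \cap \G(E)$ whose values at $\theta$ are $n,g_i$. Replace $x_i$ by
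\[ \tilde x_i=\tilde g_i\,\tilde n\,\lambda(1/f)\,\tilde g_i^{-1} \in \G(E). \]
Since $1/f \in tO^\times$ and $\tilde n$ inverts $\lambda$, we have $\tilde x_i^{\pm 1} \in \G(O)\,\lambda(t)\,\tilde g_i^{-1}$. So Lemma \ref{degree} holds for the $\tilde x_i$, and the rest of Section \ref{sec:dense} applies unchanged.\vspace{6pt}

\emph{Case 2. $E=\Q$.} The conditions on $c$ in Lemma \ref{choice} are open, so we may take $c$ rational. Then $n,u \in \G(\Q)$. Let $W$ be the exterior algebra of the Lie algebra $\mathfrak g$ of $\G$, and put $V=W/W^{\G}$, so that $V^{\G}=0$. Fix a basis of $V(\Q)$ consisting of eigenvectors of $\lambda$.

For this one module, Proposition \ref{flags} says that finitely many rational matrices are injective. Choose a prime $q$ such that $n^{\pm 1}$ and $u^{\pm 1}$ act on $V$ by $q$-integral matrices, and such that these injectivity statements remain true modulo $q$. Only finitely many primes are excluded. Define $x_i$ and $\rho$ with $t=1/q$. For nonzero $v \in V(\Q)$, let $\deg v$ be the least $d \in \Z$ such that $q^dv$ is $q$-integral, and let $\overline{v}$ be the reduction of $q^dv$ modulo $q$. The proofs of Lemma \ref{degree} and Proposition \ref{maximum} now show that $\rho(\Delta)$ fixes no nonzero vector of $V(\Q)$ when $\Delta \leq F$ is nonabelian.

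Suppose that such a $\rho(\Delta)$ is not dense. Passing to a subgroup of finite index, we may assume that its closure $H$ is connected, with Lie algebra $\mathfrak h \neq \mathfrak g$. If $\mathfrak h$ is not an ideal, then $\bigwedge^{\dim\mathfrak h}\mathfrak h$ is an $H$-stable line in $W$ that does not lie in $W^{\G}$. If $\mathfrak h$ is an ideal, then $H$ acts trivially on the complementary ideal, which is nonzero and meets $W^{\G}$ trivially. In both cases $\rho([\Delta,\Delta])$ fixes a nonzero vector of $V(\Q)$, a contradiction. Hence every nonabelian subgroup of $F$ has dense image, and $\rho$ is injective as before.
\end{proof}

\end{document}
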